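\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Conforming Delaunay triangulations]{Conforming Delaunay triangulations of polynomial size in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for each fixed $d$, every family of polytopes in $\R^d$ has a conforming Delaunay triangulation whose size is polynomial in the number of faces. The bound does not depend on angles or distances. In particular, every three-dimensional polyhedron has a conforming Delaunay tetrahedralization of polynomial size.
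\end{abstract}

\maketitle

\section{Introduction}

Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $C$ such that, for $d\ge2$, every family of convex polytopes in $\R^d$ with $n$ faces in all has a conforming Delaunay triangulation with $O_d(n^{C^d})$ simplices.
\end{thm}

Definitions are in the next section. Informally, we can place polynomially many points on the polytopes so that each vertex, edge and higher dimensional face becomes a union of simplices of the ordinary Delaunay triangulation of these points. The polytopes may have any dimensions, and they may touch or cross. Since a non-convex polygon can be cut into triangles, the theorem covers all polyhedra and all piecewise linear complexes in $\R^3$.

For planar straight line graphs, Edelsbrunner and Tan \cite{ET} proved a bound of $O(n^3)$ in 1993, and Bishop \cite{B-non} lowered it to $O(n^{2.5})$. The introduction of \cite{B-non} lists the existence of polynomial bounds in higher dimensions as an open problem. In $\R^3$, finite conforming Delaunay triangulations of arbitrary complexes were constructed by Murphy, Mount and Gable \cite{MMG}, by Cohen-Steiner, Colin de Verdi\`ere and Yvinec \cite{CCY}, and by Cheng and Poon \cite{CP}. These methods protect the vertices and edges with small balls and then refine the facets. The number of points they use depends on the geometry and is unbounded for fixed $n$. To our knowledge, no bound in terms of $n$ alone was known, even for $d=3$. One can instead relax the Delaunay condition by using visibility \cite{Sh} or weights \cite{Al}; see \cite{Ca} for a recent account of boundary recovery. We use neither relaxation.

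Theorem \ref{main} comes from a statement about nearest neighbors. A {\bf flat} is a non-empty proper affine subspace of $\R^d$.

\begin{thm}\label{flats}
Given $n$ flats in $\R^d$, there is a non-empty set $Z$ of $O_d(n^{C^d})$ points with the following property. If $G$ is one of the flats and $c\in G$, then every point of $Z$ nearest to $c$ lies in $G$.
\end{thm}

The difficulty is propagation. A point on one flat forces us to put a point on a nearby flat, that point forces another, and so on. The chain may return to the first flat slightly displaced and wind around arbitrarily often.

In his work on quadrilateral meshes, Bishop \cite{B-quad} stops propagation with {\bf sinks}. These are small configurations, installed in advance, that absorb whatever arrives and send nothing out. Paths are steered into them by bending each step within the available tolerance, as in \cite{B-non}. We borrow the name for configurations that also stop propagation, though the planar constructions themselves are not available and no result of those papers is needed. Our sinks are clusters of points near a sphere that meets the nearby flats almost orthogonally. The sphere closes up the paths that would otherwise wind. Anything that leaks out of a sink is absorbed by a larger sink around the same point, or by points on flats of lower dimension. Hence sinks have to be built only once for each dimension.

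The proof has four ingredients:
\newline (1) quadratic functions that are nearly conserved under propagation,
\newline (2) a polynomial number of auxiliary flats, called walls,
\newline (3) propagation through thin bundles of flats along a minimum spanning tree, and
\newline (4) the sinks.
\newline Treating low dimensional faces first is standard in the three-dimensional algorithms cited above. The walls are a linear relative of Mostowski's Lipschitz stratifications \cite{Mo}, in which lower strata are added to control the angles between higher ones.

Section \ref{sec-del} reduces Theorem \ref{main} to Theorem \ref{flats}. Sections \ref{sec-prop}--\ref{sec-sink} develop the four ingredients in order. Section \ref{sec-Z} defines $Z$ and states the main estimate. Sections \ref{sec-block}--\ref{sec-wide} prove its inductive step, and Section \ref{sec-end} finishes the proof.

\section{Delaunay complexes}\label{sec-del}

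Let $Z\subset\R^d$ be finite. For $c\in\R^d$, the convex hull of the points of $Z$ nearest to $c$ is called a {\bf Delaunay cell}. These cells form a polyhedral complex that covers the convex hull of $Z$. A {\bf Delaunay triangulation} is a triangulation with vertex set $Z$ that refines this complex. It {\bf conforms} to a family of polytopes if every face of every polytope is a union of its simplices. We count a polytope as one of its own faces.

\begin{lemma}\label{reduce}
Theorem \ref{flats} implies Theorem \ref{main}.
\end{lemma}

\begin{proof}
Apply Theorem \ref{flats} to the affine hulls of all faces of dimension less than $d$. We show by induction on dimension that each face $\sigma$ is a union of Delaunay cells of $Z$. Vertices belong to $Z$, because they are among the flats.

Let $G$ be the affine hull of $\sigma$. Every Delaunay cell of $Z\cap G$ is defined by some $c\in G$, and so it is also a Delaunay cell of $Z$. These cells cover $\sigma$, since $Z\cap G$ contains the vertices of $\sigma$. By induction the relative boundary of $\sigma$ is a union of cells. Thus the relative interior of any cell either lies in this boundary or misses it. It follows that a cell in $G$ whose relative interior meets $\sigma$ is contained in $\sigma$, and this completes the induction.

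Hence every Delaunay triangulation of $Z$ conforms, and it has $O_d(|Z|^{d+1})$ simplices. This is the required bound, after increasing $C$. We may also delete the points of $Z$ that lie on no polytope, since the cells inside the polytopes remain Delaunay.
\end{proof}

For a flat $A$, let $\pi_A$ be the orthogonal projection onto $A$ and put $u_A(p)=p-\pi_A(p)$. Let $T_A$ be the linear space parallel to $A$. We write $P_A$ and $P_A^\perp$ for the orthogonal projections onto $T_A$ and its orthogonal complement. A $j$-{\bf flat} is a flat of dimension $j$.

\section{Propagation between flats}\label{sec-prop}

A {\bf round function} is a function on $\R^d$ of the form
$$f(p)=\tfrac12\mu|p|^2+\ip bp+\text{constant},$$
where $\mu\in\R$. Its level sets are spheres or hyperplanes, unless it is constant. The vector $P_A^\perp\nabla f(p)$ is the same at all points $p$ of a flat $A$. We call it the {\bf defect} of $f$ on $A$ and denote it by $D_Af$. For every $p\in\R^d$,
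\begin{equation}\label{defect}
P_A^\perp\nabla f(p)=D_Af+\mu\,u_A(p).
\end{equation}

We will move points between flats in two ways. In both, the change in a round function is controlled by its defects alone, however large $\mu$ and $\nabla f$ may be. The first uses a ball tangent to both flats. For two lines in the plane it is the propagation across isosceles pieces used in \cite{B-non,B-quad}.

\begin{lemma}\label{step}
Let $B$ and $G$ be flats of equal dimension, let $p\in B$ and put $g=\dist(p,G)$. There is a point $p'\in G$ with $|p'-p|\le2g$ such that every round $f$ satisfies
$$|f(p')-f(p)|\le g\,(|D_Bf|+|D_Gf|).$$
\end{lemma}

\begin{proof}
Assume $g>0$. The map $P_G^\perp:T_B^\perp\to T_G^\perp$ is onto or has a kernel. In either case there is a unit vector $\nu\perp T_B$ with $P_G^\perp\nu=-\lambda u_G(p)/g$ for some $\lambda\in[0,1]$. Put $r=g/(1+\lambda)$ and $o=p+r\nu$. Then $\dist(o,G)=g-\lambda r=r$. Let $p'=\pi_G(o)$. Expanding $f(o)$ about $p$ and about $p'$ gives
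$$f(p)+\ip{D_Bf}{o-p}+\tfrac12\mu r^2=f(p')+\ip{D_Gf}{o-p'}+\tfrac12\mu r^2,$$
and the lemma follows.
\end{proof}

The second way is to move along a sphere. Let $B$ be a $j$-flat with $j\ge1$, let $z\in B$, and let $A$ be any flat with $t=\dist(z,A)>0$. Define $a\in T_B$ and $\Phi:\R^d\to T_B$ by
$$a=t^{-2}P_Bu_A(z),\qquad \Phi(p)=P_B(p-z)+\tfrac12|p-z|^2a .$$
Note that $|a|\le1/t$. The set $\Sigma=\{\Phi=0\}$ is the {\bf slice} of $(z,B,A)$. It is a $(d-j)$-sphere through $z$ of radius $\rho=1/|a|$. If $a=0$ it is a flat, and we put $\rho=\infty$.

For $\xi\in T_B$ the function $\Phi_\xi=\ip\xi\Phi$ is round, and
\begin{equation}\label{grad}
\nabla\Phi_\xi(p)=\xi+\ip\xi a(p-z),\qquad
|\nabla\Phi_\xi|^2=|\xi|^2+2\ip\xi a\Phi_\xi .
\end{equation}

\begin{lemma}\label{slice}
Let $f$ be round with $|D_Af|,|D_Bf|\le\Delta$. Put $\xi=P_B\nabla f(z)$ and $E=f-f(z)-\Phi_\xi$. If $K\ge1$ and $|p-z|\le Kt$, then
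$$|E(p)|\le2K^2t\Delta,\qquad|\nabla E(p)|\le3K\Delta .$$
\end{lemma}

\begin{proof}
Expanding $f$ about $z$ gives
$$E(p)=\ip{D_Bf}{p-z}+\tfrac12(\mu-\ip\xi a)|p-z|^2.$$
Let $u=u_A(z)$. By \eqref{defect},
$$t^2\ip\xi a=\ip{\nabla f(z)-D_Bf}{u}=\mu t^2+\ip{D_Af-D_Bf}u.$$
Hence $|\mu-\ip\xi a|\le2\Delta/t$, which gives both bounds.
\end{proof}

Write $\Phi'$ for the derivative of $\Phi$. A $j$-flat $G$ is {\bf transverse} at $q\in G$ if $|\Phi'(q)e|\ge\frac9{10}|e|$ for all $e\in T_G$.

\begin{lemma}\label{inverse}
Suppose $G$ is transverse at $q$.
\begin{enumerate}
\item If $v\in T_B$ and $|v-\Phi(q)|\le t/8$, there is a unique point $q(v)\in G$ within $t/4$ of $q$ with $\Phi(q(v))=v$. It depends smoothly on $v$, and $|q(v)-q|\le2|v-\Phi(q)|$. The restriction of $\Phi'(q(v))$ to $T_G$ has an inverse of norm at most $2$.
\item If $q\in\Sigma$ and $|q-z|\le\rho$, then $|q-z|\le2\dist(z,G)$.
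\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the restriction of $\Phi'(q)$ to $T_G$. Since $\Phi'$ is $1/t$-Lipschitz, the map $p\mapsto p-J^{-1}(\Phi(p)-v)$ takes the ball of radius $t/4$ about $q$ in $G$ into its interior, and contracts it by a factor $5/18$. This gives (1).

If $q\in\Sigma$, then by \eqref{grad} the number $|\Phi'(q)e|$ is the length of the projection of $e$ on the normal space of $\Sigma$ at $q$. So vectors of $T_G$ make an angle of less than $30^\circ$ with this space. On the other hand, $\Phi'(q)(q-z)=\frac12|q-z|^2a$ has length at most $\frac12|q-z|$, so $q-z$ makes an angle of at least $60^\circ$ with it. The angle between $q-z$ and $T_G$ is therefore at least $30^\circ$, which is (2).
\end{proof}

\section{Walls}\label{sec-wall}

Add one arbitrary point to the $n$ given flats. Then extend each flat to an increasing chain that has one flat in every dimension up to $d-1$. We call the resulting flats {\bf principal}. There are at most $d(n+1)$ of them.

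Let $k\ge100$ be an integer. It is an absolute constant and will be fixed in Section \ref{sec-wide}. Put
$$N_{d-1}=100^d(n+1),\qquad N_{j-1}=N_j^{\,k+5},\qquad \eps_j=N_j^{-k}.$$
We will use without comment that each $N_j$ exceeds $100d$ and $24^d$. Also
\begin{equation}\label{product}
\prod_{i>j}N_i^{33}\le N_j/2 .
\end{equation}

We define families $\cF_j$ of $j$-flats by downward induction, and write $\cF_{\ge j}=\cF_j\cup\dots\cup\cF_{d-1}$. Let $\cF_{d-1}$ consist of the principal hyperplanes. Suppose $j\ge1$ and $\cF_{\ge j}$ has been defined. For $G\in\cF_j$, let $\cL(G)$ be the set of affine functions on $G$ that are plus or minus a coordinate of $u_A$, for some $A\in\cF_{\ge j}$. A {\bf wall} of $G$ is the zero set of a non-constant function of the form
$$\lambda\ell'-\ell,\qquad \ell,\ell'\in\cL(G),\quad\lambda\in[-1,1]\cap\eps_j\mathbb Z .$$
Let $\cF_{j-1}$ consist of the principal $(j-1)$-flats and the walls of all $G\in\cF_j$. A member of $\cF_{j-1}$ is {\bf coarse} if it is principal or is a wall that arises with $\lambda=0$.

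If $|\cF_{\ge j}|\le N_j$, there are at most $12d^2N_j^{k+3}$ walls. So by induction $|\cF_{\ge j}|\le N_j$ for all $j$. There are at most $N_j^3$ coarse $(j-1)$-flats, and it is important that the exponent here does not involve $k$. Each member of $\cF_{j-1}$ lies in a member of $\cF_j$. We choose one and call it the {\bf parent}.

If $p\in G\in\cF_j$ is at distance at least $r$ from every coarse $(j-1)$-flat, then
\begin{equation}\label{slope}
|\nabla\ell|\le|\ell(p)|/r\qquad\text{for all }\ell\in\cL(G),
\end{equation}
because the zero set of a non-constant $\ell$ is coarse. Thus, away from the coarse flats, nearby flats are nearly parallel.

For a round function $f$ we put
$$\Delta_j(f;p,r)=\max\{|D_Af|:A\in\cF_{\ge j},\ \dist(p,A)\le r\}.$$
A maximum over the empty set is zero.

\section{Thin bundles}\label{sec-bundle}

In this section and the next, $1\le j\le d-1$ and $N=N_j$. A bundle of nearly parallel flats can have gaps of many different sizes. We want one point on each flat, with the mismatch between any two of the points controlled by the gap between their own flats.

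\begin{lemma}\label{bundle}
Let $t>0$, and suppose $p\in G_0\in\cF_j$ is at distance at least $N^{-21}t$ from every coarse $(j-1)$-flat. There is a family $\cB\subset\cF_j$ containing $G_0$, and there are points $p_B\in B$ for $B\in\cB$, with $p_{G_0}=p$, such that the following hold for all $B\in\cB$ and all round $f$.
\begin{enumerate}
\item $|p_B-p|\le N^{-27}t$ and $|f(p_B)-f(p)|\le t\,\Delta_j(f;p,t)$.
\item If $G\in\cF_j$ and $g=\dist(p_B,G)\le2N^{-31}t$, then $G\in\cB$, and
$$|p_G-p_B|\le4Ng,\qquad|f(p_G)-f(p_B)|\le4Ng\,\Delta_j(f;p_B,4Ng).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the closed ball of radius $N^{-21}t/4$ about $p$. By \eqref{slope},
\begin{equation}\label{harnack}
\dist(q,G)\le2\dist(q',G)\qquad\text{for }B,G\in\cF_j\text{ and }q,q'\in B\cap U.
\end{equation}
Put $h=N^{-30}t$. Choose an integer $0\le m\le N$ so that no member of $\cF_j$ has its distance from $p$ in $(mh,(m+1)h]$. Let $\cB$ consist of the members within $mh$ of $p$. Give each pair $B,B'\in\cB$ the weight
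$$\omega(B,B')=\dist(B\cap U,B'\cap U)\le2Nh,$$
and take a minimum spanning tree. Starting from $p_{G_0}=p$, define the other points by applying Lemma \ref{step} along the edges of the tree.

By \eqref{harnack}, a step that starts in $U$ and follows an edge of weight $\omega$ has length at most $4\omega$. It changes $f$ by at most $4\omega$ times the larger of the two defects. By induction all the points lie within $8N^2h\le N^{-27}t$ of $p$, and hence in $U$. This proves (1).

In (2), inequality \eqref{harnack} gives
$$\dist(p,G)\le\dist(p,B)+\dist(\pi_B(p),G)\le mh+2g\le(m+1)h,$$
so $G\in\cB$. Moreover $\omega(B,G)\le g$. Since the tree is minimal, every edge on the tree path from $B$ to $G$ has weight at most $g$. Summing over these edges, of which there are fewer than $N$, proves (2).
\end{proof}

\section{Sinks}\label{sec-sink}

Suppose $z\in B\in\cF_j$, $A\in\cF_{\ge j}$ and $t=\dist(z,A)>0$. We construct the {\bf sink} of $(z,B,A)$, and call $t$ its {\bf scale}. Let $a,\Phi,\Sigma,\rho$ be as in Section \ref{sec-prop}.

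{\bf Step 1: crossings.} A {\bf crossing} is a pair $(o,G)$ such that $G\in\cF_j$, $o\in\Sigma\cap G$, and $G$ is transverse at $o$. Then $o$ is isolated in $\Sigma\cap G$, which is a sphere or a flat. So there are at most $2N$ crossings.

If $\rho\le2N^4t$, we {\bf select} all of them. Otherwise choose $R\in[N^4,2N^4]$ so that no crossing has $|o-z|\in(Rt,(R+N^2)t]$, and select those with $|o-z|\le Rt$. In both cases the selected crossings are within $4N^4t$ of $z$, and
\begin{equation}\label{select}
\begin{gathered}
\text{a crossing is selected if it is within $N^4t$ of $z$,}\\
\text{or within $N^2t$ of a selected crossing.}
\end{gathered}
\end{equation}
For a crossing $(o,G)$ and small $v\in T_B$, let $o(v)\in G$ be the point with $\Phi(o(v))=v$ given by Lemma \ref{inverse}.

{\bf Step 2: offsets.} We now choose several values of $v$. They have to surround the origin, and they have to keep the points $o(v)$ away from the coarse flats.

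Let $\cW$ be the set of coarse $(j-1)$-flats within $5N^4t$ of $z$. For $W\in\cW$ define a linear map $L_W:\R^d\to T_B$ by
$$\ip\xi{L_W\nu}=\ip{D_W\Phi_\xi}\nu\qquad(\xi\in T_B).$$
By \eqref{grad} its norm is at most $6N^4$. List the pairs consisting of a selected crossing $(o_i,G_i)$ and a flat $W_i\in\cW$. There are at most $2N^4$ such pairs. For each, choose a unit vector $\nu_i\in T_{G_i}$ orthogonal to $T_{W_i}$. This is possible since $\dim G_i>\dim W_i$.

Put $r=N^{-11}t$. Let $v_0$ be either $0$ or one of the vectors $\pm rL_We$, where $W\in\cW$ and $e$ is a standard basis vector. Consider
\begin{equation}\label{offset}
v=v_0+\sum_i\sigma_iL_{W_i}\nu_i,\qquad|\sigma_i|\le N^{-5}r .
\end{equation}
Then $\sum|\sigma_i|\le2r/N$ and $|v|\le12N^{-7}t$. So every crossing satisfies
\begin{equation}\label{near}
|o(v)-o|\le N^{-6}t .
\end{equation}

\begin{lemma}\label{avoid}
For each $v_0$ the numbers $\sigma_i$ can be chosen so that, for every selected crossing, $o(v)$ is at distance at least $N^{-21}t$ from every coarse $(j-1)$-flat.
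\end{lemma}

\begin{proof}
Only the flats in $\cW$ are close enough to matter. Fix $i$, and put $p=o_i(v)$ and $h=\ip{u_{W_i}(p)}{\nu_i}$. Then $\dist(p,W_i)\ge|h|$. Applying \eqref{defect} to the functions $\Phi_\xi$ gives
$$\Phi'(p)\nu_i=L_{W_i}\nu_i+ha .$$
We also have $\Phi'(p)\,\partial p/\partial\sigma_i=L_{W_i}\nu_i$. By Lemma \ref{inverse}, $\partial p/\partial\sigma_i$ differs from $\nu_i$ by at most $2|h|/t$. Hence $\partial h/\partial\sigma_i\ge\frac12$ whenever $|h|\le t/4$.

So, with the other variables fixed, the values of $\sigma_i$ for which $|h|<N^{-21}t$ lie in one interval of length at most $4N^{-21}t$. If the variables are chosen independently and uniformly, this event has probability at most $2N^{-5}$. The sum of these probabilities over $i$ is at most $4/N<1$.
\end{proof}

Fix one such $v$ for each $v_0$. These vectors are the {\bf offsets}.

{\bf Step 3: bundles.} For each offset $v$ and each selected crossing $(o,G)$, apply Lemma \ref{bundle} to $o(v)\in G$. The sink consists of all the resulting points, each marked with the $j$-flat on which it was placed. It includes the points $o(v)$ themselves. Its size is at most $(2dN^3+1)\cdot2N\cdot N\le N^6$.

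\begin{lemma}\label{sink}
Let $f$ be round, and put $\Delta=\Delta_j(f;z,5N^4t)$ and $M=\max_{W\in\cW}|D_Wf|$.
\begin{enumerate}
\item Every point of the sink is within $5N^4t$ of $z$, and is at distance at least $N^{-21}t/2$ from every coarse $(j-1)$-flat.
\item Points $y,y'$ of the sink with the same offset satisfy $|f(y)-f(y')|\le N^9t\Delta$.
\item Every point $y$ of the sink satisfies
$$|f(y)-f(z)|\le2N^{-11}tM+61N^8t\Delta.$$
\item There is an offset all of whose points $y$ satisfy
$$f(y)-f(z)\ge\frac{N^{-11}tM}{2\sqrt d}-61N^8t\Delta.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{near} and Lemmas \ref{avoid} and \ref{bundle}. Let $\xi=P_B\nabla f(z)$. By Lemma \ref{slice} with $K=5N^4$, and Lemma \ref{bundle}(1), a point $y$ with offset $v$ satisfies
$$|f(y)-f(z)-\ip\xi v|\le60N^8t\Delta .$$
This gives (2).

Let $M_0=\max_{W\in\cW}|D_W\Phi_\xi|$. The gradient bound in Lemma \ref{slice} shows that $|M-M_0|\le15N^4\Delta$. By the definition of $L_W$, we have $|\ip\xi{v_0}|\le rM_0$ for every $v_0$, and $\ip\xi{v_0}\ge rM_0/\sqrt d$ for some $v_0$. The sum in \eqref{offset} changes these inner products by at most $2rM_0/N$. Parts (3) and (4) follow.
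\end{proof}

Parts (3) and (4) are what allows a large sink to absorb a much smaller one at the same point.

\section{The point set}\label{sec-Z}

We build sets $Z_0,\dots,Z_{d-1}$ in which each point of $Z_j$ is marked with a member of $\cF_j$ that contains it. Let $Z_0$ consist of the points in $\cF_0$. Given $z\in Z_{j-1}$, let $B$ be the parent of its mark. Put $z$ into $Z_j$ with the mark $B$. In addition, for every $A\in\cF_{\ge j}$ that does not contain $z$, put the sink of $(z,B,A)$ into $Z_j$.

Let $Z$ be $Z_{d-1}$ with the marks removed. It contains the points of every $Z_j$. Since $|Z_j|\le2N_j^7|Z_{j-1}|$, inequality \eqref{product} gives
\begin{equation}\label{size}
1\le|Z|\le N_0^2 .
\end{equation}

For the rest of the proof we fix $y\in Z$, and a sequence $y_0,\dots,y_{d-1}=y$ of marked points that produced it. If $y_i$ came from a sink at $y_{i-1}$, let $t_i$ be the scale of that sink and let $A_i\in\cF_{\ge i}$ be the flat that defined it. Thus $t_i=\dist(y_{i-1},A_i)$. If $y_i$ was copied from $y_{i-1}$, put $t_i=0$. Statements about $A_i$ refer only to indices with $t_i>0$. Put
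$$\tau_j=\sum_{i>j}N_i^9t_i .$$

\begin{lemma}\label{history}
Let $0\le j\le d-1$.
\begin{enumerate}
\item We have $|y-y_j|\le\tau_j$, and $\dist(y,A_i)\le2\tau_j$ for $i>j$. For round $f$,
$$|f(y)-f(y_j)|\le\tau_j\,\Delta_j(f;y,2\tau_j).$$
\item If $G$ is a principal $j$-flat, then $\tau_j\le N_j\dist(y,G)$.
\item If $z\in\R^d$, $t'\ge0$ and $\dist(z,A_i)\le t'$ for all $i>j$, then
$$t'+|y-z|\le\tfrac12N_j\,(t'+|y_j-z|).$$
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{sink}, $|y_i-y_{i-1}|\le N_i^9t_i$ and
$$|f(y_i)-f(y_{i-1})|\le N_i^9t_i\,\Delta_{i-1}(f;y_{i-1},N_i^9t_i).$$
Summing over $i>j$ gives (1).

For (2), let $\gamma=\dist(y,G)$ and $i>j$. The flat $G$ lies in a principal $(i-1)$-flat, which is coarse. So Lemma \ref{sink}(1) gives
$$N_i^9t_i\le N_i^{31}\dist(y_i,G)\le N_i^{31}(\gamma+\tau_i).$$
Thus $\gamma+\tau_{i-1}\le(1+N_i^{31})(\gamma+\tau_i)$. Now use $\tau_{d-1}=0$ and \eqref{product}.

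In (3) we have $t_i\le t'+|y_{i-1}-z|$. Hence $t'+|y_i-z|\le(1+N_i^9)(t'+|y_{i-1}-z|)$, and \eqref{product} applies again.
\end{proof}

We want to show that $y$ is not a nearest point of $Z$ for any point of a given flat that misses $y$. The induction requires this with a margin. For $r>0$ and $c\in\R^d$, let $m_j(r,c)$ be the largest of $r$ and the numbers
$$\frac{r\dist(c,A)}{r+\dist(y,A)},\qquad A\in\cF_{\ge j},\quad\dist(y,A)\le N_jr .$$
This function is $1$-Lipschitz in $c$ and increasing in $r$, and $m_j\le m_{j-1}$.

\begin{thm}\label{margin}
Suppose $G\in\cF_j$, $\gamma=\dist(y,G)>0$ and $\tau_j\le N_j\gamma$. Then for every $c\in G$,
\begin{equation}\label{goal}
|c-y|^2-\dist(c,Z\cap G)^2\ge24^{-j}\,\gamma\,m_j(\gamma,c).
\end{equation}
\end{thm}

The distance to the empty set is infinite, so \eqref{goal} includes the claim that $Z$ meets $G$. If $j=0$, then $G=\{c\}\subset Z$ and $m_0(\gamma,c)=\gamma$, so both sides equal $\gamma^2$.

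\section{Blocking points}\label{sec-block}

In Sections \ref{sec-block}--\ref{sec-wide} we suppose that $j\ge1$ and that Theorem \ref{margin} holds for $j-1$. We also suppose that $G\in\cF_j$ satisfies its hypotheses and that \eqref{goal} fails at some $c\in G$. We will reach a contradiction. Write
$$N=N_j,\quad\eps=\eps_j,\quad\theta=24^{-(j-1)},\quad x=\pi_G(y),\quad z=y_{j-1},\quad t=t_j .$$

For a wall $W$ of $G$, let $s=s_W$ be the signed distance to $W$ in $G$, with the sign chosen so that $s(c)\ge0$. Call $W$ {\bf good} if $\tau_{j-1}\le N_{j-1}\dist(y,W)$, so that the induction hypothesis applies to it. The next lemma says that $c$ is far from each good wall, and that $x$ is nearly on the same side as $c$.

\begin{lemma}\label{wall}
If $W$ is a good wall of $G$ and $\delta=\dist(y,W)$, then
$$s(c)\ge\tfrac16\theta\,m_{j-1}(\delta,c)>0\qquad\text{and}\qquad s(x)\ge-\gamma .$$
\end{lemma}

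\begin{proof}
Let $c'=\pi_W(c)$ and $m=m_{j-1}(\delta,c)$. Note that $\delta^2=\gamma^2+s(x)^2$. We have
\begin{align*}
|c-y|^2&=|c'-y|^2+s(c)^2-2s(c)s(x),\\
\dist(c,Z\cap G)^2&\le\dist(c',Z\cap W)^2+s(c)^2 .
\end{align*}
Subtract these and apply the induction hypothesis at $c'$. This shows that the left side of \eqref{goal} is at least $\theta\delta(m-s(c))-2s(c)s(x)$. The right side of \eqref{goal} is at most $\theta\delta m/2$. Since \eqref{goal} fails,
$$s(c)\,(\theta\delta+2s(x))>\theta\delta m/2 .$$
The second factor is at most $3\delta$, which gives the first claim. It is also positive, so $s(x)>-\delta/2$. This implies $s(x)\ge-\gamma$.
\end{proof}

We say the gap is {\bf narrow} if $\gamma\le N^{-32}t$, and then we put $S=N^3\gamma$. Otherwise it is {\bf wide}, and we put $S=N^{38}\gamma$. Recall that $\tau_{j-1}=N^9t+\tau_j\le N^9t+N\gamma$.

If the gap is wide, then $\tau_{j-1}\le2N^{41}\gamma$, so every wall of $G$ is good. If it is narrow, then $\tau_{j-1}\le2N^9t$, so every wall at distance at least $N^{-32}t$ from $y$ is good. In the narrow case we also have $|x-y_j|\le(N+1)\gamma$, so Lemma \ref{sink}(1) gives
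\begin{equation}\label{far}
\dist(x,W)\ge N^{-21}t/4\qquad\text{for every coarse $(j-1)$-flat $W$.}
\end{equation}
Thus the coarse walls of $G$ are good in both cases.

Let $\cA$ be the set of flats in $\cF_{\ge j}$ within $S$ of $y$. Let $\cL\subset\cL(G)$ be the set of functions that come from flats in $\cA$. Choose $\ell_1\in\cL$ to maximize $\ell_1(c)$.

We claim $\ell_1(c)>0$. If not, every $\ell\in\cL$ vanishes at $c$, since $\cL=-\cL$. By Lemma \ref{wall}, $c$ lies on no coarse wall of $G$. So every $\ell\in\cL$ vanishes identically, and every flat in $\cA$ contains $G$. By Lemma \ref{history}(1), $\cA$ contains the mark of $y_j$ and the flats $A_i$ with $i>j$. Hence the mark of $y_j$ is $G$. If $i>j$ were the first index with $t_i>0$, we would have $y_{i-1}=y_j\in G\subset A_i$, which is impossible. So $y=y_j\in G$. This contradicts $\gamma>0$ and proves the claim.

Let $\kappa=\ell_1/\ell_1(c)$, an affine function on $G$. For $q\in G$ define the round function
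$$f_q(p)=\tfrac12|p-q|^2-\tfrac12\kappa(q)|p-c|^2 .$$
Its defects are
\begin{equation}\label{Dfq}
D_Af_q=\kappa(q)u_A(c)-u_A(q).
\end{equation}
The walls force these defects to be small, as follows. For $\ell\in\cL$ choose $\lambda\in[-1,1]\cap\eps\mathbb Z$ so that $w_\ell=\lambda\ell_1-\ell$ satisfies $0\le w_\ell(c)\le\eps\ell_1(c)$.

\begin{lemma}\label{small}
Suppose $s_0\ge0$ and $s_W(x)\ge-s_0$ for every wall $W$ of $G$, with either choice of sign if $c\in W$. If $q\in G$, $|q-y|\le S$ and $A\in\cA$, then
$$|D_Af_q|\le\sqrt d\,\Big(2\eps S+(s_0+S)\max_{\ell\in\cL}|\nabla w_\ell|\Big).$$
\end{lemma}

\begin{proof}
Each $w_\ell$ is either a non-negative constant or equals $|\nabla w_\ell|s_W$ for a wall $W$. Since $|q-x|\le S$, we get $w_\ell(q)\ge-(s_0+S)|\nabla w_\ell|$. Also $|\ell_1(q)|\le2S$. Hence
$$\ell(q)-\kappa(q)\ell(c)=\kappa(q)w_\ell(c)-w_\ell(q)\le2\eps S+(s_0+S)|\nabla w_\ell| .$$
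Applying this to $\ell$ and to $-\ell$ bounds each coordinate of \eqref{Dfq}.
\end{proof}

We say that $p\in Z\cap G$ is a {\bf blocking point} if there is a $q\in G$ such that
\begin{equation}\label{block}
\begin{gathered}
\kappa(q)>0,\qquad|D_Af_q|\le\gamma\ \text{ for all }A\in\cA,\\
|p-q|\le\gamma/2,\qquad f_q(p)\ge f_q(y)-\gamma^2/8 .
\end{gathered}
\end{equation}

\begin{lemma}\label{noblock}
There is no blocking point.
\end{lemma}

\begin{proof}
Suppose \eqref{block} holds, and put $h=|y-q|\ge\gamma$. Then
$$\kappa(q)\big(|c-y|^2-|c-p|^2\big)=h^2-|p-q|^2+2\big(f_q(p)-f_q(y)\big)\ge h^2/2 .$$
It is enough to show that $\kappa(q)m_j(\gamma,c)\le12h/\theta$, for then \eqref{goal} holds at $c$, contrary to assumption.

First, $\kappa(q)\gamma\le12h/\theta$. This is clear if $\kappa\equiv1$. Otherwise $\{\kappa=0\}$ is a coarse wall, at some distance $\delta\ge\gamma$ from $y$, and Lemma \ref{wall} gives
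$$\kappa(q)=\frac{s(q)}{s(c)}\le\frac{6(\delta+h)}{\theta\delta}\le\frac{12h}{\theta\gamma}.$$
Second, every flat $A$ in the definition of $m_j(\gamma,c)$ belongs to $\cA$. So by \eqref{Dfq},
$$\kappa(q)\dist(c,A)\le h+\dist(y,A)+\gamma\le\frac{2h}\gamma\,(\gamma+\dist(y,A)).$$
Together these prove the bound.
\end{proof}

In the next two sections we find a blocking point.

\section{Narrow gaps}\label{sec-narrow}

Suppose $\gamma\le N^{-32}t$, so that $S=N^3\gamma\le N^{-29}t$. The blocking point will come from the bundle that contains $y_j$.

A good wall has $s(x)\ge-\gamma$, and any other wall is within $N^{-32}t$ of $x$. So Lemma \ref{small} applies with $s_0=N^{-32}t$. By \eqref{slope} and \eqref{far}, each $\ell\in\cL$ has $|\nabla\ell|\le8N^{24}\gamma/t$. Hence $|\nabla w_\ell|\le16N^{24}\gamma/t$. For $A\in\cA$ and $q\in G$ within $S$ of $y$, we obtain
\begin{equation}\label{narrowdefect}
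|D_Af_q|\le\sqrt d\,(2\eps N^3+32N^{-5})\gamma\le N^{-4}\gamma .
\end{equation}

We have $\dist(y_j,G)\le2N\gamma\le2N^{-31}t$. So by Lemma \ref{bundle}(2), the bundle containing $y_j$ has a point $q\in Z\cap G$ with $|q-y_j|\le8N^2\gamma$. In particular $|q-y|\le S$. By Lemma \ref{bundle}(2), Lemma \ref{history}(1) and \eqref{narrowdefect},
$$|f_q(q)-f_q(y)|\le(8N^2+N)\gamma\cdot N^{-4}\gamma\le\gamma^2/8 .$$

It remains to check that $\kappa(q)>0$. If $\kappa$ is not constant, its zero set is a coarse wall. For this wall $s(x)\ge-\gamma$ by Lemma \ref{wall}, and $|s(x)|>S$ by \eqref{far}. So $s(x)>S$, and therefore $s(q)>0$. Thus $p=q$ is a blocking point.

\section{Wide gaps}\label{sec-wide}

Now suppose the gap is wide. Rescale so that $\gamma=1$. Then
$$0\le t<N^{32},\qquad S=N^{38},\qquad|y-z|\le N+5N^4t\le6N^{36}.$$
Call a quantity {\bf negligible} if its size is at most $\eps N^{O(1)}$, where the exponent is an absolute constant that does not depend on $k$. We make only finitely many such estimates, and compare them only with fixed powers of $N$. Since $\eps=N^{-k}$, all of these comparisons hold once $k$ is a large enough absolute constant. This is how $k$ is chosen.

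Every wall of $G$ is good, so Lemma \ref{small} applies with $s_0=1$. Since $S\le N_{j-1}$, the flat that defines $\ell_1$ occurs in the definition of $m_{j-1}(\delta,c)$ for every $\delta\ge1$. So Lemma \ref{wall} gives $s_W(c)\ge\theta\ell_1(c)/(12S)$ for every wall $W$. As $w_\ell(c)\le\eps\ell_1(c)$, it follows that $|\nabla w_\ell|\le12\eps S/\theta$. By Lemma \ref{small} and Lemma \ref{history}(1),
\begin{equation}\label{negl}
\begin{gathered}
D_Af_q\ \text{ and }\ f_q(y)-f_q(y_j)\ \text{ are negligible}\\
\text{for all $A\in\cA$ and all $q\in G$ with $|q-y|\le S$.}
\end{gathered}
\end{equation}

Geometrically, \eqref{Dfq} and \eqref{negl} say that the flats near $y$ almost share the hinge $\{\kappa=0\}$, which may be at infinity. The slices at $z$ are then almost spheres of rotation about this hinge. The next lemma concludes that they cross $G$ on the same side of the hinge as $c$.

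\begin{lemma}\label{cross}
Consider the sink of $(z,B,A)$, and suppose its scale $t_*$ lies in $[N^{-6},N^{32}]$. Let $b$ be a point of its slice with $\beta=1+|y-b|\le N^{37}$. Then there is a crossing $(o,G)$ with $|o-b|\le5\beta$, such that $\kappa>0$ at all points of $G$ within $t_*/4$ of $o$.
\end{lemma}

\begin{proof}
Both $A$ and $B$ belong to $\cA$. We use Lemma \ref{slice} with $K=N^{45}$, which covers all points within $S$ of $y$.

We first locate the crossing approximately. If $\kappa\equiv1$, put $q=\pi_G(b)$ and $a_0=0$. Otherwise let $W=\{\kappa=0\}$ and $s=s_W$. Define $q\in G$ by $\pi_W(q)=\pi_W(b)$ and $s(q)=\dist(b,W)$. We have $\dist(b,G)\le\beta$. Lemma \ref{wall} gives $s(\pi_G(b))\ge-\beta$, so
$$0\le s(q)-s(\pi_G(b))\le3\beta .$$
Thus $|q-b|\le4\beta$ in both cases.

In the second case we claim that $s(q)\ge t_*/2$. Suppose not. Then $w=\pi_W(b)$ is within $t_*/2$ of $b$. Since $\kappa(w)=0$, we have $f_w(p)=\frac12|p-w|^2$. By \eqref{negl} its defects on $A$ and $B$ are negligible, and in particular so is $\dist(w,A)$. Since $\Phi(b)=0$, Lemma \ref{slice} shows that $|b-w|^2-|z-w|^2$ is negligible. But $|z-w|\ge t_*-\dist(w,A)$, while $|b-w|<t_*/2$. This contradiction proves the claim. We put $a_0=\nabla s/s(q)$, so that $|a_0|\le2/t_*$.

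For $e\in T_G$ consider the round function
$$g_e(p)=\ip e{p-q}+\tfrac12\ip e{a_0}|p-q|^2 .$$
It vanishes at $q$, and also at $b$. The latter is clear if $\kappa\equiv1$. Otherwise, with $s_b=s(\pi_G(b))$, it follows from
$$P_G(b-q)=(s_b-s(q))\nabla s,\qquad|b-q|^2=2s(q)(s(q)-s_b).$$
As in \eqref{grad}, we get $|\nabla g_e(b)|=|e|$. Also $\nabla g_e(q)=e$.

Let $|e|=1$ and $\lambda=1+\ip e{a_0}=\kappa(q+e)/\kappa(q)$. By \eqref{defect} and \eqref{Dfq}, every $A'\in\cA$ satisfies
$$D_{A'}g_e=u_{A'}(q+e)-\lambda u_{A'}(q)=\lambda D_{A'}f_q-D_{A'}f_{q+e},$$
and this is negligible. Put $\xi(e)=P_B\nabla g_e(z)$. By Lemma \ref{slice}, the function $g_e-g_e(z)-\Phi_{\xi(e)}$ and its gradient are negligible at $b$ and at $q$. This has three consequences.

First, $|\nabla\Phi_\xi(b)|=|\xi|$ by \eqref{grad}, so $|\xi(e)|-1$ is negligible. Thus the linear map $e\mapsto\xi(e)$ is nearly an isometry from $T_G$ to $T_B$. It is onto, because both spaces have dimension $j$.

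Second, $\ip{\xi(e)}{\Phi(q)}$ is negligible, because $g_e(q)=g_e(b)$ and $\Phi(b)=0$. Hence $\Phi(q)$ is negligible.

Third, $\nabla\Phi_{\xi(e)}(q)-e$ is negligible. The map $\xi\mapsto P_G\nabla\Phi_\xi(q)$ is the adjoint of the restriction of $\Phi'(q)$ to $T_G$. So the singular values of this restriction differ negligibly from $1$.

Lemma \ref{inverse}(1) with $v=0$ now gives a point $o\in\Sigma\cap G$ at negligible distance from $q$. Since $\Phi'$ is $1/t_*$-Lipschitz, $G$ is transverse at $o$. The remaining assertions follow from $|q-b|\le4\beta$ and, when $\kappa$ is not constant, from $s(q)\ge t_*/2$.
\end{proof}

We still have to find a sink in which this crossing is selected. If $t>0$, let $(o_0,G_0)$ be the selected crossing and $v$ the offset that produced $y_j$. Then $|y_j-o_0|\le t$.

{\bf Case 1: $t\ge1$.} Apply Lemma \ref{cross} to the sink that produced $y_j$, with $b=o_0$. Here $\beta\le(N+2)t$, so $|o-o_0|\le N^2t$. By \eqref{select} the crossing $(o,G)$ is selected.

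Put $p=q=o(v)\in Z\cap G$. This point is within $S$ of $y$, and $\kappa(q)>0$ by \eqref{near}. It has the same offset as $y_j$. All flats of $\cF_{\ge j}$ within $5N^4t$ of $z$ belong to $\cA$. So Lemma \ref{sink}(2) and \eqref{negl} show that $f_q(p)-f_q(y)$ is negligible. Thus $p$ is a blocking point.

\medskip
In the remaining cases $t<1$, so $|y-z|\le6N^4$. Put
$$t'=\max\{\dist(z,A):A\in\cF_{\ge j},\ \dist(z,A)\le N^5\},\qquad\beta=1+|y-z| .$$
The flat $G$ and the flats $A_i$ with $i>j$ are within $N^5$ of $z$, and hence within $t'$ of $z$. In particular $1\le t'+|y-z|$. So Lemma \ref{history}(3) gives
\begin{equation}\label{beta}
1\le\beta\le N(t'+|y_j-z|).
\end{equation}

{\bf Case 2: $t<1$ and $t'<N^2t$.} Since $|y_j-z|\le5N^4t$, inequality \eqref{beta} gives $t\ge N^{-6}$. Apply Lemma \ref{cross} to the sink that produced $y_j$, this time with $b=z$. We claim that the resulting crossing $(o,G)$ is selected.

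This is automatic if $\rho\le2N^4t$. Otherwise $|o_0-z|\le2N^4t\le\min(\rho,N^5)$. Then $\dist(z,G_0)\le t'$, and Lemma \ref{inverse}(2) gives $|o_0-z|\le2t'$. Hence $|y_j-z|\le3N^2t$, and by \eqref{beta},
$$|o-z|\le5\beta\le20N^3t\le N^4t .$$
The claim follows from \eqref{select}. As in Case 1, $o(v)$ is a blocking point.

{\bf Case 3: $t<1$ and $t'\ge N^2t$.} This includes the case $t=0$. Here we use a larger sink. We have $|y_j-z|\le5N^2t'$, so \eqref{beta} gives $1\le\beta\le6N^3t'$. Thus $N^{-6}\le t'\le N^5$. By the definition of $t'$, the set $Z_j$ contains a sink at $z$ of scale $t'$. Apply Lemma \ref{cross} to it with $b=z$. The resulting crossing $(o,G)$ has $|o-z|\le30N^3t'\le N^4t'$, so it is selected.

Put $q=o$ and $f=f_q$. Then $\kappa(q)>0$ and $|q-y|\le S$. Let $M'$ be the maximum of $|D_Wf|$ over the coarse $(j-1)$-flats $W$ within $5N^4t'$ of $z$. This number need not be small. However, $t\le t'$, so it bounds the number $M$ that Lemma \ref{sink} attaches to the smaller sink. By \eqref{negl}, the number $\Delta$ in that lemma is negligible for both sinks.

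By Lemma \ref{sink}(4), the larger sink has an offset $v'$ such that $p=o(v')\in Z\cap G$ satisfies
$$f(p)-f(z)\ge\frac{N^{-11}t'M'}{2\sqrt d}-\text{negligible}.$$
By Lemma \ref{sink}(3) for the smaller sink, or trivially if $t=0$,
$$f(y_j)-f(z)\le2N^{-11}tM'+\text{negligible}.$$
Since $t'\ge N^2t\ge4\sqrt d\,t$, these estimates and \eqref{negl} give $f(p)\ge f(y)-\frac18$. Finally, $|p-q|\le N^{-6}t'\le\frac12$ by \eqref{near}. So $p$ is a blocking point.

\section{The proof of Theorem \ref{main}}\label{sec-end}

Sections \ref{sec-narrow} and \ref{sec-wide} produce a blocking point in every case, which contradicts Lemma \ref{noblock}. This completes the inductive step and proves Theorem \ref{margin}.

\begin{proof}[Proof of Theorems \ref{flats} and \ref{main}]
Let $G$ be one of the given flats, of dimension $j$, and let $y\in Z\setminus G$. Since $G$ is principal, Lemma \ref{history}(2) shows that Theorem \ref{margin} applies. The right side of \eqref{goal} is positive. So every $c\in G$ is strictly closer to $Z\cap G$ than to $y$. By \eqref{size},
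$$|Z|\le\big(100^d(n+1)\big)^{2(k+5)^{d-1}},$$
where $k$ is an absolute constant. This proves Theorem \ref{flats}, and Theorem \ref{main} follows from Lemma \ref{reduce}.
\end{proof}

The proof gives a little more than was stated. Every Delaunay triangulation of $Z$ conforms, however ties between cospherical points are broken. Also, the subdivided faces have the Gabriel property: if a $j$-simplex of the triangulation lies in a $j$-face of the input, then its smallest circumscribed ball has no point of $Z$ in its interior.

We have made no effort to keep the exponent small, and for $d=2$ our bound is far weaker than those of \cite{ET,B-non}. Some growth with $d$ is unavoidable. Indeed, $d$ families of $n$ parallel $(d-1)$-cubes can cross in $n^d$ points, and each of these must be a vertex. Is the true bound $n^{O(d)}$? What is the correct exponent for polyhedra in $\R^3$?

\end{document}
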